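\documentclass{amsart}
\usepackage{amscd,amssymb}
\usepackage{fullpage}

\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Zp}{{\mathbb{Z}_p}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\E}{{\mathbf{E}}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\DD}{{\mathbb{D}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\CH}{{\mathcal{H}}}
\newcommand{\CM}{{\mathcal{M}}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\bQ}{\overline{Q}}
\newcommand{\bu}{\bullet}
\newcommand{\ot}{\otimes}
\newcommand{\Gm}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Sg}{\Sigma}
\newcommand{\lm}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\mxi}{\mathfrak{m}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ext}{\operatorname{Ext}}
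\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\spec}{\operatorname{spec}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Failure of weak chromatic splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

In~\cite{ho} Hovey records the chromatic splitting conjecture of
Hopkins, which describes how each chromatic layer of the sphere is
attached to the layers beneath it.  The weak form of the conjecture is
known to hold at heights one and two.  Counterexamples at heights $p$
and $p+1$ have recently appeared in~\cite{oai}, but the question has
remained open when the prime $p$ is large compared with the height.
Here we show that the weak form is false at every height greater than
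two, for every prime.

We begin with some background.  Fix a prime $p$, let $S_p$ be the
$p$-complete sphere, let $L_n$ be localisation with respect to $E(n)$,
and put $\hS_n=L_{K(n)}S$.  There is a pullback square
\[ \begin{CD}
 L_nS_p @>>> \hS_n \\
 @VVV @VVV \\
 L_{n-1}S_p @>{\iota_n}>> L_{n-1}\hS_n,
\end{CD} \]
so the passage from height $n-1$ to height $n$ is governed by
$\iota_n$.  The weak conjecture says that $\iota_n$ has a retraction.
This would give a retraction of $L_{n-1}V\to L_{n-1}L_{K(n)}V$ for
every finite $p$-torsion spectrum $V$.  The strong conjecture adds that
the complementary summand is a wedge of $2^n-1$ suspensions of spectra
$L_mS_p$ with $0\leq m<n$.

The case $n=1$ is classical.  For $n=2$ a retraction exists at all
primes: see~\cite{ho,shya} for $p\geq 5$, \cite{ghm} for $p=3$
and~\cite{bgh} for $p=2$, where the list of summands has to be
amended~\cite{be}.  At general heights, Barthel, Schlank, Stapleton and
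Weinstein~\cite{bssw} have verified the rational prediction, and
Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou~\cite{bmr} have
shown that $L_{K(n-1)}\iota_n$ has a retraction when $p-1$ does not
divide $n-1$.  The manuscripts~\cite{oai} disprove the strong form for
$n=3$ and $p\geq 5$, and the weak form for $n=p\geq 5$ and for $n=p+1$
with $p\geq 7$.  One of them~\cite{oaif} shows that for $p>n+1$ the
predicted summands do occur as the quotients of a filtration starting
with $\iota_n$, and leaves the existence of a retraction undecided.

Our main result is as follows.

\begin{theorem}\label{thm-main}
 Let $p$ be any prime, and suppose that $h<n<2h$.  Then every map
 $\hS_n\to L_hS_p$ sends $1\in\pi_0\hS_n$ to a torsion element, and no
 suspension of $L_hS_p$ is a retract of $L_h\hS_n$.  In particular,
 $\iota_n$ has a retraction if and only if $n\leq 2$.
\end{theorem}

This comes from a relation between the rational homotopy groups at two
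different heights.  We will construct classes
$\xi_{i,n}\in\Q\ot\pi_{1-2i}\hS_n$ for $i\geq 1$, which vanish for
$i>n$, and for which $\xi_{1,n},\ldots,\xi_{n,n}$ are exterior
generators of $\Q\ot\pi_*\hS_n$ over $\Qp$.  In the next statement,
recall that the homotopy groups of a $K(h)$-local spectrum form a
module over $\pi_*\hS_h$.

\begin{theorem}\label{thm-relation}
 Suppose that $0<h<n$ and $i>n-h$.  Then for some $m$ there are
 elements $y\in\pi_{1-2i}\hS_n$ and $z\in\pi_{1-2i}\hS_h$, with
 rational images $p^m\xi_{i,n}$ and $p^m\xi_{i,h}$, such that
 \[ f_*(y)=f_*(1)\,z \]
 for every dualisable object $X$ of the $K(h)$-local category and every
 map of spectra $f\colon\hS_n\to X$.
\end{theorem}

Although the classes $\xi_{i,n}$ are rational, the failure of splitting
persists for torsion spectra of any type.

\begin{theorem}\label{thm-torsion}
 Let $p$ be any prime, and suppose that $1\leq t\leq n-5$.  Then there
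 is a generalised Moore spectrum $V$ of type $t$ for which the map
 $L_{n-1}V\to L_{n-1}L_{K(n)}V$ has no retraction.
\end{theorem}

By combining Theorem~\ref{thm-relation} with~\cite{bmr} we also find
that, at most primes, none of the predicted summands of positive height
is present.

\begin{theorem}\label{thm-summands}
 Suppose that $n\geq 3$, that $p-1$ does not divide $n-1$, and that
 $0<m<n$.  Then no suspension of $L_mS_p$ is a retract of
 $L_{n-1}\hS_n$.
\end{theorem}

The idea of the proof is a Whitney sum formula.  The determinant that
appears in Gross-Hopkins duality~\cite{hogr,st} is that of the
Dieudonn\'e module of a formal group of height $n$, and its logarithm
gives $\xi_{1,n}$ up to a scalar.  The other $\xi_{i,n}$ are higher
characteristic classes of the same module.  Where the universal
deformation has height exactly $h$, its $p$-divisible group is an
extension of an \'etale group of height $n-h$ by a formal group of
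height $h$.  The \'etale part has no $i$'th class when $i>n-h$, so
$\xi_{i,n}$ and $\xi_{i,h}$ become equal.  A retraction would have to
carry the first to the second by way of $L_hS_p$, whose negative
homotopy groups are torsion.

To make this precise we need a version of the $p$-adic regulator
of~\cite{huki,ta} that is defined over the Witt vectors of any perfect
ring.  We construct this first, then apply it to $p$-divisible groups,
and finally pass to homotopy groups.  Only Theorem~\ref{thm-summands}
uses~\cite{bmr}, and no proof uses~\cite{oai} or~\cite{oaif}.

\bigskip

We regard cosimplicial abelian groups as cochain complexes in the usual
way.  A \emph{bundle} over a cosimplicial ring $A^\bu$ is a
cosimplicial module $V^\bu$ whose terms are projective of a fixed
finite rank, such that each structure map $A^s\to A^{s'}$ induces an
isomorphism $A^{s'}\ot_{A^s}V^s\to V^{s'}$.  A $p$-divisible group over
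$A^\bu$ is defined in the same way.  We write $\vp$ for the Frobenius
map of an $\Fp$-algebra $R$, and also for the induced maps of the Witt
rings $W(R)$ and $W_r(R)$.  The colimit of $R$ along $\vp$ is denoted
by $R_\perf$.

If $Z_\bu$ is a simplicial smooth affine scheme, or a formal completion
of one, we write $\Om(Z_\bu)$ for the total complex of its de~Rham
double complex.  This is a differential graded algebra, with
differential $\partial$.  The forms of positive degree span an ideal
$\Om^+(Z_\bu)$ with quotient $\OO(Z_\bu)$.  For $a\in\Om(Z_\bu)$ we
write $a^0$ for the image of $a$ in $\OO(Z_\bu)$, and $a_0$ for the
component of $a$ on $Z_0$.

Let $G$ be $GL_N$, or a group of invertible block upper triangular
matrices, considered as a group scheme over $\Z_{(p)}$.  Let $B_\bu G$
be its bar construction, and put $A^s=\OO(G^s)$.  It is a consequence
of Kempf's vanishing theorem~\cite[II.4.7 and II.4.11]{ja} that
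\begin{equation}\label{eq-kempf}
 H^j(k\ot A^\bu)=0 \qquad\text{for $j>0$ and $k=\Fp$ or $\Q$.}
\end{equation}
Thus $\Om^+(B_\bu G)$ and $\Om(B_\bu G)$ have the same rational
cohomology in positive degrees.  After extending scalars to $\C$, this
is the singular cohomology of $BG(\C)$, by Grothendieck's comparison
theorem.  The components of the de~Rham Chern character therefore give
classes
\[ \ch_i\in\Q\ot H^{2i}\Om^+(B_\bu GL_N) \qquad (i\geq 1), \]
and the following properties can be read off from topology.
\begin{itemize}
 \item[(i)] On a block upper triangular subgroup, $\ch_i$ is the sum of
  the corresponding classes of the diagonal blocks.
 \item[(ii)] If $i>N$ then $\ch_i$ is a sum of products of classes of
  positive degree.
 \item[(iii)] If $\sigma$ denotes the cohomology suspension, then
  $\sigma(\ch_1)\cdots\sigma(\ch_N)$ is nonzero in the de~Rham
  cohomology of $GL_N$ over any field of characteristic zero.
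\end{itemize}

\begin{definition}
 Put $\tA^s=W((A^s/p)_\perf)$.  Let $P^s$ be the $p$-completed divided
 power envelope of the kernel of $A^s\ot\tA^s\to(A^s/p)_\perf$, with
 divided powers compatible with those of $p$.  The matrix entries $x_j$
 identify $G^s$ with an open subscheme of an affine space, so $P^s$ is
 the completed divided polynomial algebra over $\tA^s$ on the elements
 $t_j=x_j-[x_j]$, where brackets denote Teichm\"uller representatives.
 The de~Rham differential of $A^s$ extends $\tA^s$-linearly to
 $P^s\ot_{A^s}\Om^*_{A^s}$.  We write $\Om_P$ for the total complex of
 the resulting double complex.  It is a differential graded algebra that
 receives a map from $\Om(B_\bu G)$, and $a\mapsto a^0$ maps it onto
 $P^\bu$.
\end{definition}

\begin{lemma}\label{lem-ell}
 For $j\geq 2$ there is a homomorphism
 $\ell\colon H^j\Om^+(B_\bu G)\to H^{j-1}(P^\bu)$, given by
 $\ell[c]=[a^0]$ for any $a\in\Om_P$ with $\partial a=c$.  It is
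 natural in $G$, and it vanishes on products of two classes in
 $H^*\Om^+(B_\bu G)$.
\end{lemma}
\begin{proof}
 By the divided power Poincar\'e lemma, the inclusion
 $\tA^\bu\to\Om_P$ is a quasi-isomorphism.  The complex $\tA^\bu$ is
 $p$-complete and torsion-free, and its reduction modulo $p$ is a
 filtered colimit of copies of $A^\bu/p$.  It follows
 from~\eqref{eq-kempf} that $\Om_P$ has no cohomology in positive
 degrees.  Thus $a$ exists and is unique up to a boundary, and $a^0$ is
 a cocycle because $c^0=0$.  If $c$ is the boundary of an element of
 $\Om^+(B_\bu G)$ then we can take $a$ to be that element, and $a^0=0$.
 Hence $\ell$ is well defined, and it is clearly natural.  Finally, if
 $c$ and $c'$ are cocycles in $\Om^+(B_\bu G)$ and $c=\partial a$, then
 $cc'=\partial(ac')$ and $(ac')^0=0$.
\end{proof}

\begin{proposition}\label{prop-classes}
 To each perfect cosimplicial $\Fp$-algebra $R^\bu$ and each bundle $V$
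 over $W(R^\bu)$ one can attach classes
 \[ \lm_i(V)\in\Q\ot H^{2i-1}(W(R^\bu)) \qquad (i\geq 1). \]
 They commute with base change in $R^\bu$, they are additive on short
 exact sequences, and $\lm_i(V)=0$ if the rank of $V$ is less than $i$.
\end{proposition}
\begin{proof}
 Let $R$ be a perfect ring.  A point of $G(W(R))^s$ is a ring map
 $A^s\to W(R)$, and its reduction modulo $p$ induces a map
 $\tA^s\to W(R)$.  As $pW(R)$ has divided powers, these two maps extend
 to a map $P^s\to W(R)$, compatibly with the cosimplicial structure.  A
 cocycle in $P^d$ therefore gives a $d$-cocycle on the group $G(W(R))$
 with values in $W(R)$, naturally in $R$.  This defines a cohomology
 class of the simplicial presheaf $B_\bu G(W(-))$ on perfect affine
 schemes, with coefficients in the sheaf $W\OO$.

 That sheaf has no higher Zariski cohomology on affine schemes, so the
 cohomology group is unchanged if we replace the presheaf by the
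 associated Zariski stack.  A finitely generated projective
 $W(R)$-module is free as soon as it is free modulo $p$.  Thus, for
 $G=GL_N$ the stack classifies projective $W(R)$-modules of rank $N$,
 and for a group with two diagonal blocks it classifies short exact
 sequences of projective modules of the appropriate ranks.

 A bundle $V$ of rank $N$ is a map from $\spec(R^\bu)$ to the first of
 these stacks, and we define $\lm_i(V)$ to be the pullback of
 $\ell(\ch_i)$.  Compatibility with base change is clear.  Additivity
 follows from~(i) and the naturality of $\ell$, and the last claim
 follows from~(ii) and the vanishing of $\ell$ on products.
\end{proof}

We also need to know that these classes can be nonzero.  This is
essentially the comparison between the regulator and Lazard's primitive
classes in~\cite{huki}, but it is quicker to argue directly than to
match up the definitions.

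\begin{lemma}\label{lem-theta}
 Let $G$ be $GL_N$ over a field of characteristic zero, and let $\hG$
 be its formal completion at the identity.  There is a ring map
 $\theta\colon H^*\OO(B_\bu\hG)\to H^*_{dR}(G)$ with the following
 property.  If $c\in\Om^+(B_\bu G)$ is a cocycle of degree at least
 two, and $a\in\Om(B_\bu\hG)$ satisfies $\partial a=c|_{B_\bu\hG}$,
 then $\theta[a^0]=\pm\sigma[c]$.
\end{lemma}
\begin{proof}
 Let $\pi\colon E_\bu G\to B_\bu G$ be the universal bundle, with
 $E_sG=G^{s+1}$.  Let $Y_s$ be the completion of $E_sG$ along the
 diagonal, so that $Y_0=G$ and $\pi$ maps $Y_\bu$ to $B_\bu\hG$.  Write
 $L$ for the vector space spanned by the differentials of the matrix
 entries.  The $q$-forms on $E_sG$ or $Y_s$ are obtained by tensoring
 the ring of functions with $\Lambda^q(L^{\oplus(s+1)})$, and this
 description respects the cosimplicial structure.  The cosimplicial
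 vector space $L^{\oplus(\bu+1)}$ is homotopy equivalent to zero, so
 the same is true of the $q$-forms for each $q>0$
 (compare~\cite{bhdj}).  Thus $\Om^+(E_\bu G)$ and $\Om^+(Y_\bu)$ are
 acyclic, and we can define $\theta$ to be the composite
 \[ H^*\OO(B_\bu\hG)\xrightarrow{\pi^*}H^*\OO(Y_\bu)
    \xleftarrow{\simeq}H^*\Om(Y_\bu)\to H^*_{dR}(Y_0). \]
 Choose $b\in\Om^+(E_\bu G)$ with $\partial b=\pi^*c$.  By the
 definition of the suspension, the closed form $b_0$ on the fibre $G$
 represents $\pm\sigma[c]$.  The element $e=\pi^*a-b|_{Y_\bu}$ is a
 cocycle in $\Om(Y_\bu)$ with $e^0=\pi^*a^0$.  Moreover $a_0=0$,
 because it is a form of positive degree on a point, so $e_0=-b_0$.
 The claim follows.
\end{proof}

From now on, $C(X,M)$ denotes the set of continuous maps from $X$ to
$M$, and all group cohomology is continuous.

\begin{proposition}\label{prop-nonzero}
 Let $k$ be a finite field, and put $K=W(k)[1/p]$.  Let $U$ be a
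 compact $p$-adic analytic group, and let $\rho\colon U\to GL_N(W(k))$
 be a continuous homomorphism whose derivative
 $K\ot_{\Qp}\Lie(U)\to\mathfrak{gl}_N(K)$ is an isomorphism.  Let $V$
 be the corresponding bundle over $W(C(U^\bu,k))=C(U^\bu,W(k))$.  Then
 $\lm_1(V)\cdots\lm_N(V)$ is nonzero in $H^*(U;K)$.
\end{proposition}
\begin{proof}
 We may shrink $U$, and so assume that it is uniform and that
 $\rho\equiv 1\pmod{p^2}$.  By a theorem of
 Lazard~\cite[V.2.3.10]{la}, the ring $H^*(U;K)$ can be computed with
 locally analytic cochains.  The hypothesis means that $\rho$
 identifies the formal group of $U$, extended to $K$, with the formal
 group $\hG$ of $G=GL_N$ over $K$.  Taking Taylor series at the
 identity therefore gives a ring map
 $\tau\colon H^*(U;K)\to H^*\OO(B_\bu\hG)$.

 Let $c$ be an integral cocycle representing a nonzero multiple of
 $\ch_i$, and choose $a\in\Om_P$ with $\partial a=c$.  As $\rho$ is
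 trivial modulo $p$, the map $\tA^s\to C(U^s,W(k))$ factors through the
 map $\tA^s\to\Zp$ given by the identity element of $G^s$.
 Specialising $a$ along the latter map gives an element $\bar{a}$ whose
 coefficients are divided power series over $\Zp$ in the entries of the
 matrices $g-1$.  We can regard $\bar{a}$ as an element of
 $\Om(B_\bu\hG)$, and then $\partial\bar{a}=c|_{B_\bu\hG}$.

 The relevant multiple of $\lm_i(V)$ is represented by the cochain
 $\bar{a}^0\circ\rho$.  This is analytic because
 $\rho\equiv 1\pmod{p^2}$, and its Taylor series is $\bar{a}^0$.
 Lemma~\ref{lem-theta} now gives
 $\theta\tau(\lm_i(V))=\pm\sigma(\ch_i)$, and the claim follows
 from~(iii).
\end{proof}

We turn to $p$-divisible groups.  If $\GG$ is such a group over a
perfect ring $R$, we write $\DD(\GG)$ for the value of its
contravariant Dieudonn\'e crystal on $W(R)$.  The facts that we need
are in~\cite{bbm}.  The module $\DD(\GG)$ is projective, of rank equal
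to the height of $\GG$.  The functor $\DD$ is exact and commutes with
base change.  There is a natural injection
$F\colon\vp^*\DD(\GG)\to\DD(\GG)$ whose cokernel is a projective
$R$-module, of rank equal to the dimension of $\GG$.

\begin{lemma}\label{lem-fixed}
 Let $\GG$ be a $p$-divisible group of dimension zero or one over a
 perfect cosimplicial ring $R^\bu$.  Then $\lm_i(\DD(\GG))$ is fixed by
 $\vp$.
\end{lemma}
\begin{proof}
 Put $\DD=\DD(\GG)$.  By naturality we have
 $\vp\lm_i(\DD)=\lm_i(\vp^*\DD)$.  In dimension zero $F$ is an
 isomorphism, and we are done.  In dimension one, the cokernel of $F$
 is a line bundle $L$ over $R^\bu$.  The Teichm\"uller homomorphism
 $R^\times\to W(R)^\times$ lifts line bundles functorially, so we get a
 line bundle $[L]$ over $W(R^\bu)$ with $[L]/p=L$.  The fibre product
 $\DD'=\DD\times_L[L]$ fits into exact sequences
 \[ 0\to\vp^*\DD\to\DD'\to[L]\to 0, \qquad
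    0\to[L]\xrightarrow{p}\DD'\to\DD\to 0. \]
 Thus $\DD'$ is a bundle, and additivity gives
 $\lm_i(\vp^*\DD)=\lm_i(\DD)$.
\end{proof}

This lemma lets us remove the assumption of perfectness.  For any
cosimplicial $\Fp$-algebra $R^\bu$ we put
\[ \CH^d(R^\bu)=\Q\ot\varprojlim_r H^d(W_r(R^\bu))^\vp, \]
where the superscript denotes the subgroup fixed by $\vp$.  Note that
the limit is taken before rationalising.  Thus, two integral elements
agree in $\CH^d$ precisely when a single power of $p$ kills their
difference for all $r$.

\begin{proposition}\label{prop-pdiv}
 To each $p$-divisible group $\GG$ of dimension zero or one over a
 cosimplicial $\Fp$-algebra $R^\bu$ one can attach classes
 $\lm_i(\GG)\in\CH^{2i-1}(R^\bu)$.  They commute with base change, they
 are additive on short exact sequences, and $\lm_i(\GG)=0$ if the
 height of $\GG$ is less than $i$.  If $R^\bu$ is perfect then
 $\lm_i(\GG)$ is the image of $\lm_i(\DD(\GG))$.
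\end{proposition}
\begin{proof}
 In the perfect case, Lemma~\ref{lem-fixed} shows that a multiple of
 $\lm_i(\DD(\GG))$ comes from $H^{2i-1}(W(R^\bu))^\vp$, so we can use
 the last sentence as a definition.  In general,
 $H^d(W_r(R^\bu_\perf))$ is the colimit of $H^d(W_r(R^\bu))$ along
 $\vp$.  Passing to such a colimit does not change the fixed subgroup.
 Indeed, a fixed element that is killed by a power of $\vp$ is zero,
 and if $\vp^N(\vp x-x)=0$ then $\vp^Nx$ is fixed and has the same
 image in the colimit as $x$.  Hence
 $\CH^d(R^\bu)=\CH^d(R^\bu_\perf)$, and the claims follow from
 Proposition~\ref{prop-classes}.
\end{proof}

We now bring in Morava $E$-theory.  Let $\E_n$ be the commutative ring
spectrum associated to the Honda formal group of height $n$ over
$k_n=\mathbb{F}_{p^n}$, so that
$\pi_0\E_n=W(k_n)[\![u_1,\ldots,u_{n-1}]\!]$.  Let $\Gm_n$ be the
extended stabiliser group, and let $I_h$ denote the invariant ideal
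$(p,v_1,\ldots,v_{h-1})$, or its degree zero part in an even periodic
ring.  The spectra $\E_n^s=L_{K(n)}(\E_n^{\wedge(s+1)})$ form a
cosimplicial ring spectrum under $\hS_n$, and
\[ \pi_*\E_n^\bu=C(\Gm_n^\bu,\pi_*\E_n) \]
is the complex of continuous cochains~\cite[Theorem 12 and Lemma
14]{st}.  In particular, each $\E_n^s$ is even periodic and Landweber
exact.

The ring $\pi_0\E_n^s$ is complete at $I_n$, and modulo $I_n$ the
$p^r$-series of its formal group is a unit multiple of $x^{p^{nr}}$.
By Weierstrass preparation, the kernels of the maps $p^r$ are finite
free group schemes, and they form a $p$-divisible group $\GG$ of height
$n$ over $\pi_0\E_n^\bu$.  We write $\HH_n$ for its reduction to the
perfect cosimplicial ring
$k_n^\bu=C(\Gm_n^\bu,k_n)=\pi_0\E_n^\bu/I_n$, and we put
\[ \lm_{i,n}=\lm_i(\DD(\HH_n))\in\Q\ot H^{2i-1}(\Gm_n;W(k_n)). \]

\begin{lemma}\label{lem-rigid}
 Suppose that $0<h\leq n$, and put $R^\bu=\pi_0\E_n^\bu/I_h$.  Then
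 $\lm_i(\GG)\in\CH^{2i-1}(R^\bu)$ is the image of $\lm_i(\HH_n)$ under
 the inclusion $k_n^\bu\to R^\bu$.
\end{lemma}
\begin{proof}
 We have $R^s=C(\Gm_n^s,k_n[\![u_h,\ldots,u_{n-1}]\!])$.  Let
 $\mxi^\bu$ be the kernel of the reduction map $R^\bu\to k_n^\bu$,
 which is left inverse to the inclusion.  Then
 $W_r(R^\bu)=W_r(k_n^\bu)\oplus W_r(\mxi^\bu)$.  On the second summand
 the series $\sum_j\vp^j$ converges, so $1-\vp$ is an automorphism of
 that complex, and its cohomology has no nonzero fixed elements.  The
 inclusion and the reduction thus induce mutually inverse isomorphisms
 on $\CH^{2i-1}$.  The reduction takes $\lm_i(\GG)$ to $\lm_i(\HH_n)$
 by naturality.
\end{proof}

To compare two heights, we recall some facts about generalised Moore
spectra from~\cite[Sections 4, 7 and 8]{host}.  Such a spectrum $M$ of
type $h$ is obtained from $S$ by taking $h$ successive cofibres of self
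maps, and $BP_*M=BP_*/J$ for an invariant ideal
$J=(p^{a_0},\ldots,v_{h-1}^{a_{h-1}})$.  The unit $S\to M$ factors
through a generalised Moore spectrum of type $t$ for each $t\leq h$.
We have $L_{K(h)}Y\wedge M=L_hY\wedge M$ for all $Y$.  There is a tower
of such spectra $M$ under $S$ for which $X$ is the homotopy limit of
the spectra $X\wedge M$ whenever $X$ is $K(h)$-local.  If $X$ is
dualisable then the groups $\pi_d(X\wedge M)$ are finite, and so
\begin{equation}\label{eq-lim}
 \pi_dX=\varprojlim_M\pi_d(X\wedge M).
\end{equation}

Fix $h$ with $0<h<n$, and put
\[ T^s=L_{K(h)}(\E_n^s\wedge\E_h^s), \qquad
   Q^s=\pi_0(\E_n^s\wedge\E_h^s). \]
Then $T^\bu$ is a cosimplicial spectrum under $L_{K(h)}\hS_n$, which
receives maps from $\E_n^\bu$ and $\E_h^\bu$ compatible with the
evident maps from $\hS_n$ and $\hS_h$.  By Landweber exactness we have
$\pi_0(T^\bu\wedge M)=Q^\bu/J$.  The next result is the algebraic form
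of Theorem~\ref{thm-relation}.

\begin{proposition}\label{prop-whitney}
 Suppose that $i>n-h$, and put $d=2i-1$.  Then for some $m$ there are
 classes $\alpha\in H^d(\Gm_n;W(k_n))$ and
 $\beta\in H^d(\Gm_h;W(k_h))$, with rational images $p^m\lm_{i,n}$ and
 $p^m\lm_{i,h}$, that have the same image in $H^d(Q^\bu/J)$ for every
 $J$ as above.
\end{proposition}
\begin{proof}
 Put $\bQ^\bu=Q^\bu/I_h$.  This receives maps from
 $\pi_0\E_n^\bu/I_h$ and from $\pi_0\E_h^\bu/I_h=k_h^\bu$, and the two
 formal groups obtained by base change are identified, compatibly with
 the cosimplicial structure.  In particular, the formal group of $\GG$
 has height exactly $h$ over $\bQ^\bu$.  As the \'etale rank of $\GG$
 is then constant, there is a functorial connected-\'etale
 sequence~\cite[II.4.9]{me}.  Its connected part is the $p$-divisible
 group of the formal group, so over $\bQ^\bu$ it takes the form
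 \[ 0\to\HH_h\to\GG\to\GG^{\mathrm{et}}\to 0. \]
 The group $\GG^{\mathrm{et}}$ has height $n-h<i$.  By
 Proposition~\ref{prop-pdiv} and Lemma~\ref{lem-rigid}, we have
 \[ \lm_i(\HH_n)=\lm_i(\GG)=\lm_i(\HH_h) \quad\text{in }\CH^d(\bQ^\bu). \]
 After clearing denominators, we obtain $m$, $\alpha$ and $\beta$ such
 that $\alpha$ and $\beta$ have the same image in $H^d(W_r(\bQ^\bu))$
 for all $r$.

 Now fix $J$, and let $I^s$ be the kernel of $Q^s/J\to\bQ^s$.  This
 ideal contains $p$, and we can choose a multiple $N$ of $nh$ such that
 $(I^s)^{N+1}=0$ for all $s$.  The ghost map
 \[ w\colon W_{N+1}(Q^s/J)\to Q^s/J, \qquad
    w(x_0,\ldots,x_N)=\sum_j p^jx_j^{p^{N-j}} \]
 kills $W_{N+1}(I^s)$, because $j+p^{N-j}\geq N+1$.  It therefore
 induces a map $W_{N+1}(\bQ^\bu)\to Q^\bu/J$ of cosimplicial rings.
 For $x\in k_n^s$, the composite $W(k_n^s)\to W_{N+1}(\bQ^s)\to Q^s/J$
 sends $[x]$ to the image of $[x]^{p^N}=[x]$.  As $p$ is nilpotent in
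 the target, this composite is the same as the standard map
 $W(k_n^s)\to\pi_0\E_n^s\to Q^s/J$.  The same holds with $h$ in place
 of $n$, so $\alpha$ and $\beta$ agree in $H^d(Q^\bu/J)$.
\end{proof}

It remains to translate this into homotopy theory.  Given a
cosimplicial spectrum $X^\bu$ under $X$, we write $F^s\pi_*X$ for the
kernel of the map to $\pi_*\Tot_{s-1}X^\bu$.  There is a spectral
sequence with $E_2^{s,t}=H^s(\pi_tX^\bu)$, and
$F^s\pi_{t-s}X/F^{s+1}\pi_{t-s}X$ embeds naturally in $E_\infty^{s,t}$.

Let $Z_s$ be the fibre of $\hS_n\to\Tot_{s-1}\E_n^\bu$, so that
$Z_0=\hS_n$.  The Hopkins-Ravenel theorem implies that there is an
integer $c$ for which all the maps $Z_{s+c}\to Z_s$ are null;
see~\cite[proof of Corollary 15]{st} or~\cite[Proposition 10.10]{ma}.
Partial totalisations are finite limits, so this property is preserved,
with the same $c$, by any exact functor.  After applying such a functor
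to $\hS_n\to\E_n^\bu$ we therefore have $F^c=0$ and $d_r=0$ for $r>c$,
and the spectral sequence converges strongly.

\begin{lemma}\label{lem-bounds}
 \begin{itemize}
  \item[(a)] For each $d$, every class in $H^d(\Gm_n;\pi_0\E_n)$ has a
   $p$-power multiple that detects an element of $F^d\pi_{-d}\hS_n$.
   This gives an isomorphism of rings
   $\Q\ot H^*(\Gm_n;\pi_0\E_n)=\Q\ot\pi_{-*}\hS_n$.
  \item[(b)] Suppose that $0<h\leq n$ and $d>0$.  Then there is an
   integer $b$ such that
   \[ p^bF^{d+1}\pi_{-d}(L_{K(h)}\hS_n\wedge M)=0 \]
   for every generalised Moore spectrum $M$ of type $h$, where the
   filtration comes from $L_{K(h)}\E_n^\bu\wedge M$.
  \item[(c)] If $h<n$ then $T^\bu\wedge M$ gives the same filtration as
   in~(b).
 \end{itemize}
\end{lemma}
\begin{proof}
 The central element $1+p$ of $\Gm_n$ acts trivially on cohomology, and
 it acts on $\pi_{2j}\E_n$ as the scalar $(1+p)^{\pm j}$.  Thus
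 $H^*(\Gm_n;\pi_{2j}\E_n)$ is killed by $(1+p)^{|j|}-1$, which is
 nonzero for $j\neq 0$.  The odd homotopy groups vanish, and there are
 only finitely many differentials and filtration quotients in each
 degree, so~(a) follows.

 For~(b), the localisation theorem~\cite[Chapter 7]{ra} gives
 $\pi_*(L_{K(h)}\E_n^s\wedge M)=v_h^{-1}\pi_*\E_n^s/J$.  Choose a power
 $v$ of $v_h$ that is invariant modulo $J$, and whose degree $2e$
 satisfies $(1+p)^e\equiv 1\pmod{p^{a_0}}$.  Then $E_2^{s,2j}$ is the
 colimit along $v$ of the groups
 $H^s(\Gm_n;(\pi_*\E_n/J)_{2j+2re})$ for $r\geq 0$.  As before, each of
 these is killed by $(1+p)^{|j|}-1$.  The group in~(b) is built from
 subquotients of $E_2^{s,s-d}$ with $d<s<c$, so it is killed by a power
 of $p$ that does not depend on $M$.

 For~(c), consider the bicosimplicial group
 $\pi_*(\E_n^s\wedge\E_h^{s'}\wedge M)$, whose diagonal is
 $\pi_*(T^\bu\wedge M)$.  We have
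 $\E_h^{s'}\wedge M=\E_h^{\wedge(s'+1)}\wedge M$.  So for fixed $s$,
 Landweber exactness identifies the complex in $s'$ with the Amitsur
 complex of the ring map
 \[ v_h^{-1}\pi_*\E_n^s/J\to\pi_*(\E_n^s\wedge\E_h)/J. \]
 This map is faithfully flat, because $\spec(\pi_0\E_h)$ is a flat
 cover of the stack of $p$-local formal groups of height at most $h$.
 By flat descent and the Eilenberg-Zilber theorem, the map
 $L_{K(h)}\E_n^\bu\wedge M\to T^\bu\wedge M$ induces an isomorphism on
 $E_2$ terms, and thus on $E_\infty$ terms.  It is therefore injective
 on the quotients $F^s/F^{s+1}$, and induction on $s$ shows that the
 two filtrations agree.
\end{proof}

\begin{definition}
 We let $\xi_{i,n}\in\Q\ot\pi_{1-2i}\hS_n$ be the class that
 corresponds under Lemma~\ref{lem-bounds}(a) to the image of
 $\lm_{i,n}$ in $\Q\ot H^{2i-1}(\Gm_n;\pi_0\E_n)$.
\end{definition}

\begin{proposition}\label{prop-generators}
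 We have $\xi_{i,n}=0$ for $i>n$, and $\Q\ot\pi_*\hS_n$ is the exterior
 algebra over $\Qp$ on $\xi_{1,n},\ldots,\xi_{n,n}$.
\end{proposition}
\begin{proof}
 The first claim holds because $\DD(\HH_n)$ has rank $n$.  For the
 second, let $U<\Gm_n$ be the automorphism group of the Honda formal
 group over $k_n$.  This is the group of units in the maximal order of
 a central division algebra $D$ of dimension $n^2$ over $\Qp$.  It acts
 linearly on the Dieudonn\'e module, which has rank $n$ over $W(k_n)$.
 With $K=W(k_n)[1/p]$, the resulting map
 $K\ot_{\Qp}D^{\mathrm{op}}\to M_n(K)$ is an isomorphism, because the
 source is simple and the dimensions agree.
 Proposition~\ref{prop-nonzero} thus shows that
 $\lm_{1,n}\cdots\lm_{n,n}$ is nonzero, even after restriction to $U$.

 By~\cite[Theorems A and B]{bssw}, the map
 $H^*(\Gm_n;W(k_n))\to H^*(\Gm_n;\pi_0\E_n)$ is injective, and
 $\Q\ot\pi_*\hS_n$ has dimension $2^n$ over $\Qp$.  (That paper uses
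 the residue field $\overline{\mathbb{F}}_p$, which gives the same
 cohomology groups by Galois descent.)  Hence
 $\xi_{1,n}\cdots\xi_{n,n}\neq 0$.  Elements of odd degree with nonzero
 product generate an exterior algebra, and this is the whole ring by
 counting dimensions.
\end{proof}

Everything is now in place for the proofs of the theorems.

\begin{proof}[Proof of Theorem~\ref{thm-relation}]
 Put $d=2i-1$, and take $\alpha$ and $\beta$ as in
 Proposition~\ref{prop-whitney}.  By Lemma~\ref{lem-bounds}(a), after
 multiplying both by a power of $p$ we may assume that they detect
 elements $y_0\in F^d\pi_{-d}\hS_n$ and $z_0\in F^d\pi_{-d}\hS_h$.  Let
 $w\in\pi_{-d}L_{K(h)}\hS_n$ be the difference of their images.

 For each $M$, the image of $w$ in $\pi_{-d}(L_{K(h)}\hS_n\wedge M)$
 has filtration at least $d$ with respect to $T^\bu\wedge M$.  It is
 detected by the class $\alpha-\beta\in H^d(Q^\bu/J)$, which is zero, so
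 it lies in $F^{d+1}$.  By parts~(b) and~(c) of Lemma~\ref{lem-bounds},
 it is killed by a power $p^b$ that does not depend on $M$.  Put
 $y=p^by_0$ and $z=p^bz_0$.

 Now let $f\colon\hS_n\to X$ be as in the statement.  It factors
 through a map $\bar{f}\colon L_{K(h)}\hS_n\to X$.  The composite of
 $\bar{f}$ with the unit $\hS_h\to L_{K(h)}\hS_n$ is the unique
 extension of $f_*(1)$ over $\hS_h$, so
 \[ \bar{f}_*(p^bw)=f_*(y)-f_*(1)z. \]
 This element maps to zero in $\pi_{-d}(X\wedge M)$ for all $M$, so it
 is zero by~\eqref{eq-lim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
 As $h>n-h$, we can apply Theorem~\ref{thm-relation} with $i=h$.  Given
 $g\colon\hS_n\to L_hS_p$, let $f$ be its composite with the ring map
 $L_hS_p\to\hS_h$.  The ring $\Q\ot\pi_*L_hS_p$ is the field $\Qp$ in
 degree zero, so $g_*(y)$ is torsion.  Hence $f_*(1)z=f_*(y)$ is
 torsion, or in other words $f_*(1)\xi_{h,h}=0$.  If $g_*(1)$ were not
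 torsion then $f_*(1)$ would be rationally invertible, contrary to the
 fact that $\xi_{h,h}\neq 0$.  This proves the first claim.

 Suppose that we had maps $j\colon\Sg^kL_hS_p\to L_h\hS_n$ and
 $r\colon L_h\hS_n\to\Sg^kL_hS_p$ with $rj=1$.  Put
 $x=j_*(1)\in\pi_kL_h\hS_n$.  Multiplication by $x$ followed by $r$
 would give a map $g\colon\hS_n\to L_hS_p$ with $g_*(1)=1$, which is
 impossible.  For $n\geq 3$ we can take $h=n-1$, so $\iota_n$ has no
 retraction.  The cases $n\leq 2$ are the known results recalled at the
 start.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-torsion}]
 Put $h=n-1$, and take $y$ and $z$ from Theorem~\ref{thm-relation} with
 $i=2$.  By Lemma~\ref{lem-bounds}(b), with both heights equal to $h$,
 there is a power $p^b$ that kills $F^4\pi_{-3}(\hS_h\wedge M)$ for all
 $M$ of type $h$.  As $z$ has infinite order, \eqref{eq-lim} allows us
 to choose $M$ so that $p^bz$ is nonzero in
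 $\pi_{-3}(\hS_h\wedge M)$.  Let $V$ be a generalised Moore spectrum of
 type $t$ through which the unit of $M$ factors, with $BP_*V=BP_*/J'$
 say.

 We claim that $\pi_{-3}L_hV=F^4\pi_{-3}L_hV$, for the filtration that
 comes from $\E_h^{\wedge(\bu+1)}\wedge V$.  The $E_2$ term is the
 cohomology of the sheaf defined by $BP_*/J'$ over the stack of formal
 groups of height at most $h$, which is the complement of the locus
 defined by $I_{h+1}$ (see~\cite{hostlc}).  The sequence
 $v_t,\ldots,v_h$ is regular on $BP_*/J'$, so the local cohomology at
 $I_{h+1}$ vanishes below degree $h-t+1$.  It follows that
 \[ E_2^{s,u}=\Ext^{s,u}_{BP_*BP}(BP_*,BP_*/J') \qquad\text{for } s<h-t, \]
 and the right hand side vanishes when $u<s$.  As $h-t\geq 4$, this
 proves the claim.

 Suppose that $L_hV\to L_hL_{K(n)}V$ had a retraction.  Composing with
 the map $\hS_n\to\hS_n\wedge V=L_{K(n)}V$, we would get
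 $g\colon\hS_n\to L_hV$ sending $1$ to the unit of $V$.  Let $f$ be the
 composite of $g$ with $L_hV\to L_hM=\hS_h\wedge M$.  By
 Theorem~\ref{thm-relation}, the element $f_*(y)$ is the image of $z$.
 On the other hand, the claim shows that it lies in $F^4$, so it is
 killed by $p^b$.  This contradicts the choice of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-summands}]
 Theorem~\ref{thm-main} covers the case $m=n-1$, so we assume that
 $m<n-1$.  Put $\Lambda=\Q\ot\pi_*\hS_n=\Q\ot\pi_*L_{n-1}\hS_n$.
 Suppose that $0<h<n$ and that $f$ is a map from $\hS_n$ to a
 dualisable $K(h)$-local spectrum.  Applying Theorem~\ref{thm-relation}
 to the composites of $f$ with multiplication maps, we get
 \begin{equation}\label{eq-mult}
  f_*(x\,\xi_{i,n})=f_*(x)\,\xi_{i,h}
  \qquad\text{for $x\in\Lambda$ and $i>n-h$.}
 \end{equation}
 In particular, $f_*$ kills the ideal $\Lambda\xi_{n,n}$, because
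 $\xi_{n,h}=0$.

 Let $\zeta\in\pi_{-1}\hS_n$ be the class defined by the determinant.
 By~\cite[Corollary B]{bmr}, under our hypothesis on $p$ the map
 \[ (1,\zeta)\colon\hS_{n-1}\vee\Sg^{-1}\hS_{n-1}\to L_{K(n-1)}\hS_n \]
 has a retraction, say $f$.  Thus $\zeta$ is rationally a nonzero
 multiple of $\xi_{1,n}$.  For $I\subseteq\{2,\ldots,n-1\}$, write
 $\xi_{I,n}$ for the product of the $\xi_{i,n}$ with $i\in I$.
 Equation~\eqref{eq-mult} shows that $f_*$ sends $\xi_{I,n}$ and
 $\zeta\xi_{I,n}$ to the elements $\xi_{I,n-1}$ of the first and second
 summands respectively.  These are linearly independent, so the kernel
 of $f_*$ on $\Lambda$ is exactly $\Lambda\xi_{n,n}$.

 Now suppose that $j\colon\Sg^kL_mS_p\to L_{n-1}\hS_n$ has a retraction
 $r$, and let $x\in\Lambda$ be the image of $j_*(1)$.  The source of
 $j$ is $K(n-1)$-acyclic, so $f_*(x)=0$, and thus
 $x\in\Lambda\xi_{n,n}$.  By the first paragraph with $h=m$, the
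 composite of $r$ with $\Sg^kL_mS_p\to\Sg^k\hS_m$ kills $x$.  However,
 that composite sends $x$ to the unit of $\hS_m$, which is rationally
 nonzero.
\end{proof}

\begin{remark}
 We end with some comments on how these results fit with earlier work.
 Theorem~\ref{thm-main} allows arbitrary maps of spectra, so for
 $n\geq 3$ it also rules out any amended version of the strong
 conjecture that keeps $L_{n-1}S_p$ as a summand.  It does not conflict
 with the $K(n-1)$-local retractions of~\cite{bmr}.  Rather,
 Theorem~\ref{thm-relation} shows that any such retraction sends
 $\xi_{2,n}$ to $\xi_{2,n-1}$, and this prevents it from lifting to
 $L_{n-1}S_p$.  Similarly, the filtration of~\cite{oaif} exists, but for
 $n\geq 3$ its first stage does not split off.  Our obstruction gives no
 information about $L_hS_p\to L_h\hS_n$ when $n\geq 2h$, and we do not
 claim that the bound on $t$ in Theorem~\ref{thm-torsion} is sharp.

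 The use of a common coefficient ring to compare two heights goes back
 to Torii~\cite{to}.  For $h=n-1$, the connected-\'etale sequence
 appears in~\cite{bmr} as an extension of bundles on the
 Fargues-Fontaine curve, and the relation between the determinants, which
 is the case $i=1$ of the Whitney formula, is used there.  In~\cite{oaif},
 regulator classes are used to construct elements of $\pi_{1-2i}\hS_n$
 for $p>n+1$, and these are compared with classes of the \'etale part
 after the connected part has been trivialised.  The contribution of the
 connected part is what drives our argument.  The height three
 counterexample to the strong conjecture in~\cite{oai} rests, as we
 understand it, on the nonvanishing of a canonical map in rational
 homotopy.  It is thus closely related to the case $(n,h,i)=(3,2,2)$ of
 Theorem~\ref{thm-relation}, and we claim no priority for that
 nonvanishing when $p\geq 5$.
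\end{remark}

\end{document}
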